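\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}\def\SS{\mathbb{S}}
\def\WW{\mathbb{W}}\def\Z{\mathbb{Z}}\def\QQ{\mathbb{Q}}
\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cR{\mathcal{R}}
\def\cX{\mathcal{X}}
\def\fg{\mathfrak{g}}\def\fl{\mathfrak{l}}\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}\def\fp{\mathfrak{p}}\def\fu{\mathfrak{u}}
\def\fJ{\mathfrak{J}}\def\gl{\mathfrak{gl}}
\def\Pic{\mathrm{Pic}}\def\pic{\mathrm{pic}}\def\Tr{\mathrm{Tr}}
\def\GL{\mathrm{GL}}\def\Mat{\mathrm{Mat}}\def\Ind{\mathrm{Ind}}
\def\RHom{\mathrm{RHom}}\def\DR{\mathrm{DR}}\def\res{\mathrm{res}}
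\def\Ver{\mathsf{V}}\def\op{\mathrm{op}}\def\Gal{\mathrm{Gal}}

\begin{document}

\title{On Hopkins' Picard groups for the prime $p$ and chromatic level $p-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p\geq 5$ we calculate the order of the group $\kappa_{p-1}$ of exotic invertible $K(p-1)$-local spectra and all the quotients of its descent filtration. At $p=5$ the group is $(\Z/5)^3$. In contrast to the case $p=3$, some exotic elements are not localizations of exotic $E(p-1)$-local spectra. The main step is a calculation of $H^*(\GG_{p-1},E_t)$ for $0<t<2p(p-1)$.
\end{abstract}

\maketitle

\section{Introduction}

The isomorphism classes of invertible objects in a symmetric monoidal category form an abelian group, its Picard group. For spectra this group contains only the spheres. Hopkins discovered that it grows under chromatic localization \cite{HMS}. We fix a prime $p$ and write $\cK_n$ and $\cL_n$ for the $K(n)$-local and $E(n)$-local categories.

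The calculation of $\Pic(\cK_n)$ has an algebraic half and a topological half. Morava $E$-homology maps it to the Picard group of twisted modules over the Morava stabilizer group $\GG_n$. For $p$ odd and $n\geq2$, Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} have shown that this map is onto and that its target is $\Z_p^2\times\Z/2(p^n-1)$. What remains is the kernel $\kappa_n$, the group of \emph{exotic} elements. There is an analogous group $\kappa(\cL_n)$; see \cite{HS}.

The first height at which $\GG_n$ has $p$-torsion is $n=p-1$. At $p=2$ one has $\kappa_1\cong\Z/2$ \cite{HMS}. At $p=3$, building on \cite{KS}, Goerss, Henn, Mahowald and Rezk \cite{GHMR} proved that $\kappa_2\cong(\Z/3)^2$ and that $\kappa(\cL_2)\to\kappa_2$ is an isomorphism. The group $\kappa_2$ at $p=2$ was later calculated in \cite{BBGHPS}. For $p\geq5$ it is known that $\kappa_{p-1}$ has an element of order $p$ \cite{BGHS}, and Bobkova, Lachmann, Li, Lima, Stojanoska and Zhang \cite{BLLSZ} have bounded the length of its descent filtration. Its finiteness follows from the preprint \cite{O1}. To go further one needs the cohomology of $\GG_{p-1}$ below its virtual cohomological dimension. We calculate that cohomology in the required range, with the following result.

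\begin{thm}\label{main}
Let $p\geq5$ and $n=p-1$. Let $b_k$ be the number of subsets of $\{1,3,5,\dots,2n-3\}$ with sum $2kn$. The descent filtration $\kappa_n=F^1\supseteq F^2\supseteq\dots\supseteq F^{n/2}=0$ has quotients
$$
F^1/F^2\cong(\Z/p)^{2+b_1},\qquad F^k/F^{k+1}\cong(\Z/p)^{b_k}\quad(k\geq2).
$$
In particular $\kappa_n$ has order $p^{r(p)}$, where $\varphi$ is Euler's function and
$$
r(p)=1+\frac1{4n}\sum_{m\mid n}\varphi(2m)\,2^{n/m}.
$$
Furthermore, the localization map $\kappa(\cL_n)\to\kappa_n$ is not onto: its cokernel has rank at least $b_1\geq1$.
\end{thm}

The values of $r(p)$ for $p=3,5,7,11,13$ are $2,3,5,29,91$. Thus the formula reproduces the answer of \cite{GHMR} at $p=3$, while the second half of their theorem fails at all larger primes. Along the way we show that every exotic element comes from the $K$-theory of $B\GG_n$ by a $J$-homomorphism. Adding the algebraic calculation gives the full Picard group.

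\begin{thm}\label{total}
For $p\geq5$ and $n=p-1$ we have $\Pic(\cK_n)\cong\Z_p^2\times\Z/2(p^n-1)\times\kappa_n$. At $p=5$,
$$
\Pic(\cK_4)\cong\Z_5\times\Z_5\times\Z/1248\times\Z/5\times\Z/5\times\Z/5.
$$
\end{thm}

One question is left open. For $p\geq7$ we do not determine the additive extensions between the groups $F^k/F^{k+1}$. We expect $\kappa_{p-1}$ to be elementary abelian, but we do not prove this.

Section 3 states the cohomology calculation and deduces the structure of $\kappa_n$. The calculation occupies sections 4 and 5. By duality it becomes a calculation on the stack of displays, whose cohomology is the trace of a functor on the representations of $\GL_n$ of the Witt vectors. This functor divides the poles of matrix coefficients by $p$, and that reduces the problem to one block of a finite dimensional algebra. Section 6 treats the localization map.

Several of the ideas have precedents. Displays were brought into chromatic homotopy theory by Lawson \cite{Law}. Traces of Frobenius on categories are developed in \cite{GKRV}, and our use of them is modelled on the treatment of finite groups of Lie type in \cite{BNP}. The $J$-homomorphism was used to build exotic elements in \cite{BBGHPS}. Cartier operators and classes from the algebraic $K$-theory of local rings also appear in the work on chromatic splitting for $p>n+1$ in \cite{O2}. We use no results from \cite{O1} or \cite{O2}.

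\section{Background}

From now on $p\geq5$, $n=p-1$ and $q=2n$. Put $\FF=\FF_{p^n}$ and $\WW=W(\FF)$. Cohomology of profinite groups is continuous. We write Poincar\'e series in a variable $z$ and set $\Pi_m=\prod_{i=1}^m(1+z^{2i-1})$.

\subsection{Morava $E$-theory}

Let $E=E_n$, let $D$ be the division algebra of invariant $1/n$ over $\QQ_p$, and let $\SS=\cO_D^\times$ and $\GG=\GG_n=D^\times/p^\Z$. Then $H^*(\SS,E_t)=\WW\otimes H^*(\GG,E_t)$. The action of the center shows that these groups vanish unless $q$ divides $t$, and that they are killed by $p$ if $t=kq$ with $0<k<p$. Put
$$
A=E_0/p,\qquad\omega=E_2/p,\qquad V_k=E_{kq}/p=\omega^{kn},\qquad M_k=H^*(\SS,V_k).
$$
We have the usual classes $v_1\in M_1^0$ and $h_0\in M^1_1$. For $0<k<p$ the Bockstein of $v_1^k$ is a class $\alpha_k\in H^1(\GG,E_{kq})$. It reduces to $kv_1^{k-1}h_0$ and detects the generator of the image of $J$.

Let $\fm\subset A$ be the maximal ideal, let $\Omega$ be the module of top differential forms of $A$, and put $V_k^\dagger=\Omega\otimes V_k^{-1}$. The local cohomology module $H^{n-1}_\fm(V_k^\dagger)$ is the continuous dual of $V_k$. Set
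$$
P_k^s=H^{s-n+1}\bigl(\SS,H^{n-1}_\fm(V_k^\dagger)\bigr),\qquad e=n^2+n-1.
$$

The field $Q=\QQ_p(\zeta)$, with $\zeta$ a primitive $p$th root of unity, embeds in $D$. Its principal units form a subgroup $C\cong C_p\times\Z_p^n$ of $\SS$. Let $\beta$ generate $H^2(C_p,\Z_p)$, and let $\widehat M_k$ be the Farrell--Tate version of $M_k$. We need three known results.

\begin{thm}\label{tate}
\begin{enumerate}
\item (Hopkins--Miller; see \cite{Nave}.) The map $\widehat H^*(C_p,\FF)\to\widehat H^*(C_p,A)$ is an isomorphism, and $\widehat H^*(C_p,V_1)$ is free over $\FF[\beta^{\pm1}]$ on $v_1$ and $h_0$.
\item (Symonds \cite{Sy1}.) $\widehat M_k=0$ for $2\leq k\leq n$. The groups $\widehat M_1^s$ have period $q$ in $s$, and their total dimension in one period is $2^{n+1}$.
\item (Duality; see \cite{Sch,Sy2}.) There is a long exact sequence of $M_0$-modules
$$
\cdots\to(P_k^{e-s})^*\to M_k^s\to\widehat M_k^s\to(P_k^{e-s-1})^*\to\cdots.
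$$
\end{enumerate}
\end{thm}

Part (2) is the mod $p$ form of Symonds' isomorphism $\widehat H^*(\GG,E_*)\cong\FF_p[\beta_1^{\pm1},\Delta^{\pm1}]\otimes\bigwedge(\alpha_1,a_0,\dots,a_{n-1})$. Part (3) is the sequence relating homology, cohomology and Farrell--Tate cohomology for the orientable virtual Poincar\'e duality group $\SS$ of dimension $n^2$.

\subsection{Picard groups}

By \cite{Mor} there is a spectral sequence
\begin{equation}\label{picss}
E_2^{s,t}=H^s(\GG,\pi_t\pic E)\Longrightarrow\pi_{t-s}(\pic E)^{h\GG}
\end{equation}
whose abutment in degree zero is $\Pic(\cK_n)$. Here $\pi_1\pic E=E_0^\times$ and $\pi_t\pic E=E_{t-1}$ for $t\geq2$. Let $F^k\subseteq\Pic(\cK_n)$ be the part of filtration at least $kq+1$. By sparseness $\kappa_n=F^1$ and $F^k/F^{k+1}=E_\infty^{kq+1,kq+1}$. Theorem B of \cite{BLLSZ} says that there is nothing in filtration above $n^2$; that is, $F^{n/2}=0$. Up to sign, the projection
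$$
\tau:\kappa_n\to F^1/F^2\subseteq H^{q+1}(\GG,E_q)
$$
sends $Z$ to the Adams--Novikov differential $d_{q+1}$ of an invariant generator of $E_0Z$, as in \cite{GHMR}.

\subsection{Displays}

Let $W$ be the ring scheme of Witt vectors over $\FF$, with Frobenius $\sigma$ and Verschiebung $\Ver$. Let $\bar H=\Mat_n(W)$, and let $H$ be its group of units. Write matrices in blocks of sizes $1$ and $n-1$. Let $\bar H_1\subset\bar H$ be the subring with lower left block in $\Ver W$, let $H_1$ be its group of units, and define
$$
\phi:\bar H_1\to\bar H,\qquad
\begin{pmatrix}a&b\\ \Ver c&d\end{pmatrix}\longmapsto
\begin{pmatrix}\sigma a&p\,\sigma b\\ c&\sigma d\end{pmatrix}.
$$
We write $a$, $\delta$ and $\det$ for the characters given by the zeroth Witt coordinates of $a$, of $\det d$, and of the determinant.

The quotient $\cX=[H/H_1]$ for the action $h\cdot g=hg\phi(h)^{-1}$ is the stack of displays $(\mathsf P,\mathsf Q,\mathsf F,\mathsf F_1)$ of rank $n$ and dimension $1$ \cite{Zink,Lau}. We normalize this identification so that the standard representation gives the dual of $\mathsf P/\Ver W\cdot\mathsf P$. The character $a$ then gives the dual $\omega$ of $\mathrm{Lie}=\mathsf P/\mathsf Q$. On $\cX$ we define $\Omega=\omega^n\otimes\det^{-1}$, and we define $V_k$ and $V_k^\dagger$ as before.

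\begin{prop}\label{strata}
For $1\leq t<n$ there is a section $v_t$ of $\omega^{p^t-1}$ on the zero locus of $v_1,\dots,v_{t-1}$. Let $\cX_t$ be the part of that locus where $v_t$ is invertible.
\begin{enumerate}
\item The sequence $v_1,\dots,v_{n-1}$ is regular.
\item The completion of $\cX$ along its zero locus is $[\mathrm{Spf}A/\SS]$, compatibly with $\omega$ and $\Omega$.
\item Let $m=n-t$. Over $\overline{\FF}$, the stack $\cX_t$ is the classifying stack of
$$
\mathrm{Hom}(\Z_p^m,\cN_t)\rtimes(\SS_t\times\GL_m(\Z_p)),
$$
where $\SS_t$ is the height $t$ stabilizer group and $\cN_t=\ker(\sigma^{t-1}-\Ver:W\to W)$.
\end{enumerate}
\end{prop}

\begin{proof}
The section $v_t$ is the map $\mathrm{Lie}^{\otimes p^t}\to\mathrm{Lie}$ induced by $\mathsf F_1^{t-1}\mathsf F$. On the display of a $p$-divisible group it is the usual Hasse invariant. The functor from truncated Barsotti--Tate groups to truncated displays is smooth and surjective \cite{Lau}. Hence Lubin--Tate theory shows that the zero locus of $v_1,\dots,v_{t}$ is smooth of codimension $t$ at each large finite level, which gives (1). Nilpotent displays are equivalent to formal $p$-divisible groups \cite{Zink,Lau}. Together with the Kodaira--Spencer isomorphism this gives (2).

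For (3), the perfection of the preimage of $\cX_t$ in $H$ is a faithfully flat cover. Over a perfect ring, displays are equivalent to $p$-divisible groups \cite{Lau}. Here the group is the product of a formal and an \'etale group, both constant locally in the pro-\'etale topology. So $\cX_t$ is the classifying stack of the automorphism group scheme of the sum of the height $t$ Honda display and $m$ unit \'etale displays. There are no maps from a nilpotent display to an \'etale one. Maps from the unit to the Honda display are solutions of $\mathsf F_1x=x$, and in the standard basis this equation becomes $\sigma^{t-1}w=\Ver w$.
\end{proof}

\subsection{Traces}

Let $\cC$ be a small stable $\FF$-linear $\infty$-category with an exact linear endofunctor $\Phi$. The \emph{trace} $\Tr(\cC,\Phi)$ is the Hochschild homology of $\cC$ with coefficients in $(X,Y)\mapsto\RHom(X,\Phi Y)$; see \cite{GKRV}. We use the following formal properties.
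\begin{enumerate}
\item[(T1)] The trace is functorial in $(\cC,\Phi)$ and commutes with filtered colimits. If $\cC$ is a direct sum of categories, it is the sum of the traces of the diagonal entries of $\Phi$.
\item[(T2)] If $\Phi=\iota\Psi$ with $\iota:\cC'\to\cC$, then $\iota$ induces an equivalence $\Tr(\cC',\Psi\iota)\simeq\Tr(\cC,\Phi)$.
\item[(T3)] If each object is killed by a power of $\Phi$, the trace is zero.
\end{enumerate}
The third follows from the first two, applied to the kernels of the powers of $\Phi$.

For an affine group scheme $K$, let $\cD(K)$ be the bounded derived category of its finite dimensional modules. In our examples all simple modules are absolutely simple.

\begin{lem}\label{trace}
Let $K_1\subseteq K$, let $\phi:K_1\to K$ be a homomorphism such that $R\phi_*$ carries $\cD(K_1)$ to $\cD(K)$, and let $Y\in\cD(K_1)$. Then
$$
\Tr\bigl(\cD(K),R\phi_*(Y\otimes-)\bigr)\simeq R\Gamma([K/K_1],Y).
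$$
A class $\xi\in H^*(K,\FF)$ gives a natural transformation of the identity of $\cD(K)$. Applying it before or after the functor induces multiplication by the pullback of $\xi$.
\end{lem}

\begin{proof}
Each side is obtained from an ind-object of $\cD(K\times K)$ by restricting to $K_1$, tensoring with $Y$, and taking cohomology. On the left the object is the coend of $X^*\boxtimes X$. On the right it is $\cO(K)$. Matrix coefficients map the first to the second. The maps from $X_1\boxtimes X_2$ to either object are $R\Gamma(K,X_1^*\otimes X_2^*)$, by the K\"unneth and Yoneda lemmas in one case and Shapiro's lemma in the other. External products generate $\cD(K\times K)$, so the two objects agree. The last statement follows from the construction.
\end{proof}

\section{Exotic $\Pic$ at height $p-1$}

Our main technical result is the following, proved in section 5.

\begin{thm}\label{coh}
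\begin{enumerate}
\item The Poincar\'e series of $M_1$ is $(1+z)\Pi_n/(1-z^q)$.
\item For $2\leq k\leq n$ the Poincar\'e series of $M_k$ is $(1+z)\Pi_{n-1}$, and $M_k=v_1^{k-1}M_1$.
\end{enumerate}
\end{thm}

In this section we find generators for these groups and show that they survive in \eqref{picss}.

\subsection{Classes from algebraic $K$-theory}

For a $p$-complete connective spectrum $X$ of finite type, let $X^*(\GG)$ be the continuous $X$-cohomology of $B\GG$. It is formed from $\lim_{i,t}\mathrm{colim}_U\,F(B(\GG/U)_+,\tau_{\leq t}X/p^i)$, with $U$ open and normal. Let $\ell$ be the $p$-complete connective Adams summand.

\begin{prop}\label{classes}
There are classes $x_i\in H^{2i-1}(\GG,\Z_p)$ for $1\leq i\leq n$, and $y\in H^q(\GG,\Z_p)$, which lift to $\ell^*(\GG)$ and have the following property. Write $x_I=\prod_{i\in I}x_i$. Then the classes $v_1x_Iy^j$ and $h_0x_Iy^j$, for $I\subseteq\{1,\dots,n\}$ and $j\geq0$, are linearly independent in $M_1$.
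\end{prop}

\begin{proof}
The action of $\SS$ on $\cO_D\cong\WW^n$ gives compatible homomorphisms $\SS\to\GL_n(\WW/p^m)$. After $p$-completion, $K(\WW)$ is the limit of the $K(\WW/p^m)$, and all these spectra have finite type \cite{HM}. We therefore get a continuous class $\rho\in K(\WW)^0(\SS)$, from which we subtract its rank.

Let $Q'=Q\otimes\WW$ and take $\gamma\in\Gal(\overline Q/Q'(\mu_{p^\infty}))$. By Suslin \cite{Sus}, $K(\overline Q)^\wedge_p\simeq ku_p$. By Snaith \cite{Sna}, this is the connective cover of the spectrum obtained from $\Sigma^\infty_+B\mu_{p^\infty}$ by completing and inverting the Bott class. So $\gamma$ acts trivially on it, and we obtain a map $K(\WW)\to ku_p^{h\Z}=F(S^1_+,ku_p)$. The image of $\rho$ is a class $\rho_\gamma\in bu_p^0(B\SS\times S^1)$.

There is a splitting $bu_p\simeq\bigvee_{i=1}^n\Sigma^{2i}\ell$ in which the bottom class of the $i$th summand is $\mathrm{ch}_i$. Let $s$ generate $H^1(S^1)$, and write
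$$
\mathrm{ch}_i(\rho_\gamma)=y_i+x_i^\gamma s.
$$
Then $y_i$ and $x^\gamma_i$ lift to $\ell^*(\SS)$.

We restrict these classes to $C$. We may use a dense discrete subgroup $C_p\times\Z^n$, which has the same cohomology. Over $\overline Q$ the representation of $C$ is the sum of the characters $g:C\to\overline Q{}^\times$ for $g\in\Gal(Q/\QQ_p)$. The corresponding line bundles have first Chern classes $g^*(\beta+\lambda_\gamma s)$. Here $\beta$ now denotes a generator of the torsion in $H^2(C,\Z_p)$, and $\lambda_\gamma:C\to\Z_p(1)$ is the Kummer character
$$
u\longmapsto\gamma(u^{1/p^\infty})/u^{1/p^\infty}.
$$
We have $g^*\beta=\chi(g)\beta$, with $\chi$ the Teichm\"uller character. Up to units, therefore,
$$
y_n|_C=\beta^n,\qquad x_i^\gamma|_C=\beta^{i-1}\sum_g\chi(g)^{i-1}g^*\lambda_\gamma.
$$

The kernel of $C/p\to Q'(\mu_{p^\infty})^\times/p$ is generated by $\zeta$. By Kummer theory the $\lambda_\gamma$ therefore span $\mathrm{Hom}(C/C_p,\FF_p)$. The logarithm shows that this is the regular representation of $\Gal(Q/\QQ_p)$. So for each $i$ we can choose $\gamma$ with $x_i^\gamma|_C=\beta^{i-1}\lambda_i$, where $\lambda_1,\dots,\lambda_n$ reduce to a basis of eigenvectors.

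Let $x_i$ and $y$ be the transfers to $\GG$ of these $x_i^\gamma$ and of $y_n$. The element $\zeta-1$ generates $\GG/\SS$ and centralizes $C$, so transferring only multiplies the restrictions to $C$ by $n$. Finally, Theorem \ref{tate}(1) and the Leray--Hirsch theorem show that $\beta^{-1}H^*(C,V_1)$ is free over $\FF[\beta^{\pm1}]\otimes\bigwedge(\lambda_1,\dots,\lambda_n)$ on $v_1$ and $h_0$. Our classes are thus independent already on $C$.
\end{proof}

Let $\Xi\subseteq H^*(\GG,\Z_p)$ be the subalgebra generated by $y$ and the $x_i$. All its elements lift to $\ell^*(\GG)$.

\begin{cor}\label{integral}
The classes of Proposition \ref{classes} are a basis of $M_1$. For $1\leq k\leq n$ we have $H^*(\GG,E_{kq})=\alpha_k\Xi$. This $\FF_p$-vector space has Poincar\'e series $z\Pi_n/(1-z^q)$ if $k=1$, and $z\Pi_{n-1}$ if $k\geq2$.
\end{cor}

\begin{proof}
The first statement is a dimension count, using Theorem \ref{coh}(1). By Theorem \ref{coh}(2), $M_k$ is then spanned by $v_1^k\Xi$ and $v_1^{k-1}h_0\Xi$. Since $p$ kills $H^*(\SS,E_{kq})$, we have exact sequences
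$$
0\to H^s(\SS,E_{kq})\to M_k^s\to H^{s+1}(\SS,E_{kq})\to0.
$$
The Bockstein kills $v_1^{k-1}h_0\Xi$ and sends $v_1^k\xi$ to $\alpha_k\xi$. The remaining statements follow.
\end{proof}

\subsection{The $J$-homomorphism}

The complex $J$-homomorphism $bu\to\tau_{\geq2}\pic\,S^0$ and the unit of $E$ induce a map
$$
J:bu_p^{-m}(\GG)\longrightarrow\pi_m(\tau_{\geq2}\pic E)^{h\GG}.
$$

\begin{thm}\label{survive}
For $1\leq k<n/2$ we have $F^k/F^{k+1}\cong H^{kq+1}(\GG,E_{kq})$. The map $J:bu_p^0(\GG)\to\kappa_n$ is onto.
\end{thm}

\begin{proof}
Since $\pi_{kq}\pic E=0$, there is a $\GG$-equivariant composite
$$
\tau_{\geq kq}bu_p\to\tau_{\geq kq}\pic\,S^0_{(p)}\to\tau_{\geq kq+1}\pic E\to\Sigma^{kq+1}HE_{kq}.
$$
The second spectrum has homotopy $\Z/p$ in degree $kq$ and none in degree $kq+1$. So the composite factors through $\Sigma^{kq}H\Z/p$, by an element of $\mathrm{Ext}^1_\GG(\Z/p,E_{kq})$. The image of this element in $H^1(\GG,E_{kq})$ detects the generator of the image of $J$, so it is a unit multiple of $\alpha_k$.

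Given $\xi\in\Xi$ of degree $s$, lift it to $\ell^s(\GG)$ and use $\Sigma^{kq}\ell\to\tau_{\geq kq}bu_p$. The image under $J$ is represented in \eqref{picss} by a unit multiple of $\alpha_k\xi\in E_2^{s+1,kq+1}$. By Corollary \ref{integral}, every element of $E_2^{*,kq+1}$ is therefore a permanent cycle for $1\leq k<n/2$.

A differential into $E_r^{kq+1,kq+1}$ must start in one of these rows or in $E_2^{0,1}=\Z_p^\times$. The latter consists of permanent cycles too. Hence $E_\infty^{kq+1,kq+1}=E_2^{kq+1,kq+1}$, and this group is represented by elements in the image of $J$. Since $F^{n/2}=0$, the map $J$ is onto.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{main}, and of Theorem \ref{total}]
The coefficient of $z^{kq}$ in $\Pi_{n-1}$ is $b_k$, and it vanishes for $k\geq n/2$. The coefficient of $z^q$ in $\Pi_{n-1}(1+z^{q-1})/(1-z^q)$ is $b_1+2$. With Corollary \ref{integral} and Theorem \ref{survive}, this gives the filtration quotients.

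For the order, $1+\sum_{k\geq1}b_k$ is the average of $\Pi_{n-1}(z)$ over the $q$th roots of unity. At such a root $\Pi_n(z)=\Pi_n(z^{-1})=(1+z^{-1})\Pi_{n-1}(z)$, and so
$$
\Pi_{n-1}(z)+\Pi_{n-1}(z^{-1})=\Pi_n(z).
$$
(At $z=-1$ both sides vanish.) If $z^2$ has order $m$, then $\Pi_n(z)=(1-(-z)^m)^{n/m}$. This is $2^{n/m}$ for $\varphi(2m)$ such roots $z$ and zero for the others. The formula for $r(p)$ follows.

The extension of $\Z_p^2\times\Z/2(p^n-1)$ by the finite $p$-group $\kappa_n$ splits, since $\mathrm{Ext}(\Z_p,\Z/p)=0$. At $p=5$ we have $F^2=0$ and $b_1=1$.
\end{proof}

\section{Frobenius descent and poles}

\subsection{Lie algebra cohomology}

Let $\bar K$ be $\Mat_m(W)$, a product of two such rings, or one of the rings $\bar H_i$ of the next subsection. Let $K$ be its group of units. Let $\lambda$ be a character of $K$ which is a monomial in the determinants of the diagonal blocks. A module \emph{has poles $\lambda$} if its matrix coefficients lie in the coalgebra $\lambda^{-1}\cO(\bar K)$. Let $\cD(K,\lambda)$ be the bounded derived category of such modules. The functors $\cD(K,\lambda)\to\cD(K)$ are not full, but $\cD(K)$ is their colimit.

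Weights are taken for the Teichm\"uller diagonal torus, and the \emph{degree} of a weight is the sum of its coordinates. In degrees less than $p$, the coalgebra $\cO(\Mat_m(W))$ agrees with $\cO(\Mat_m)$, so its comodules are semisimple.

Let $\fJ\subset\bar K$ be an ideal defined by requiring some entries to lie in $W[\sigma]=\ker\sigma$ and the others to vanish. Let $\pi:K\to K'$ be the map on units induced by $\bar K\to\bar K/\fJ$. Let $\fn$ be the space of tangent vectors to $\fJ$ whose entries are Teichm\"uller multiples of $[\epsilon]$. Since $w[\epsilon]=[w_0\epsilon]$, it is stable under left and right multiplication by $\bar K$. Let $\Delta$ be the determinant of left multiplication on $\fn$.

\begin{lem}\label{descent}
\begin{enumerate}
\item The complex underlying $R\pi_*X$ is the Chevalley--Eilenberg complex $C^*(\fn,X)$.
\item If $\pi^*\lambda'/(\lambda\Delta)$ is regular on $\bar K$, then $R\pi_*$ lifts to a functor $\cD(K,\lambda)\to\cD(K',\lambda')$, naturally in $\lambda$ and $\lambda'$. The counit $\pi^*R\pi_*X\to X$ lifts to $\cD(K,\pi^*\lambda')$.
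\end{enumerate}
\end{lem}

\begin{proof}
Translation by $\fn$ defines a foliation of $\bar K$. Let $\DR(\bar K)=\cO(\bar K)\otimes\bigwedge^*\fn^*$ be its de Rham complex. Multiplication preserves the foliation, so this is a differential graded coalgebra.

The group $W[\sigma]$ is the divided power hull of $\GG_a$ at zero \cite[\S3.4]{BL}, and $[\epsilon]$ acts on its functions by $d/dx$. By the divided power Poincar\'e lemma, $\DR(\bar K)$ is a resolution of $\cO(\bar K/\fJ)$. Likewise $\DR(K)$ is a resolution of $\cO(K')$, by injective $K$-modules. So $R\pi_*X$ is the complex of $X$-valued forms on $K$ which are equivariant for left translation. This complex is $C^*(\fn,X)$, which proves (1).

An equivariant form is a sum of products of matrix coefficients of $X$ with left invariant forms. The latter are products of entries of $g^{-1}dg$, so by Cramer's rule they lie in $\Delta^{-1}\DR(\bar K)$. If $X$ has poles $\lambda$, then $C^*(\fn,X)$ is therefore a differential graded comodule over
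$$
\cE=(\pi^*\lambda')^{-1}\DR(\bar K).
$$
The inclusion of $\cE_0=\lambda'^{-1}\cO(\bar K/\fJ)$ in $\cE$ is a quasi-isomorphism of coalgebras. The cobar complex
$$
\bigoplus_{j\geq0}C^*(\fn,X)\otimes\cE^{\otimes j}\otimes\cE_0[-j]
$$
is thus a complex of $\cE_0$-comodules. It is quasi-isomorphic to $C^*(\fn,X)$ through $\cE$-comodules. This is the required lift, and it is strictly natural in $X$, $\lambda$ and $\lambda'$. The counit is the projection $C^*(\fn,X)\to X$. It is a map of comodules over the degree zero quotient $(\pi^*\lambda')^{-1}\cO(\bar K)$ of $\cE$.
\end{proof}

Taking $\pi=\sigma:H\to H$, we see that $\fg=\gl_n$ acts on every $H$-module. The algebra $U(\fg)^{\GL_n}$ then acts by $H$-module maps, so modules decompose according to their \emph{central characters}. The central character of a simple module of highest weight $\nu$ determines the multiset of residues mod $p$ of the coordinates of $\nu+(n-1,\dots,1,0)$.

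Put $\fl=\gl_1\times\gl_{n-1}$ and $\Lambda=H^*(\fl,\FF)$.

\begin{lem}\label{lie}
\begin{enumerate}
\item The Poincar\'e series of $\Lambda$ is $(1+z)\Pi_{n-1}$. As a module over $H^*(\fg,\FF)$ it is generated in degrees $0$ and $1$.
\item Every class in $H^*(\fg,\FF)$ is the restriction of a class in $H^*(H,\FF)$ which comes from $\cD(H,\det^p)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) we show by induction that $H^*(\gl_m)$ has series $\Pi_m$ for $m\leq n$. Use the Hochschild--Serre spectral sequence of the subalgebra $\fl_m=\gl_1\times\gl_{m-1}$, and write $\gl_m/\fl_m=\fu\oplus\fu^*$. The action of $\gl_1$ shows that only the modules $\bigwedge^i\fu\otimes\bigwedge^i\fu^*$ contribute. Each has a Weyl filtration with one trivial quotient. The other quotients have highest weights $(1^j,0,\dots,0,(-1)^j)$ with $j>0$, and hence non-trivial central character.

So $E_2=H^*(\fl_m)\otimes\FF[c]/c^m$, with $c$ the invariant $2$-form. We have $d_2=c\,\partial$, where $\partial$ is a differential and a derivation which sends the generator $w$ of $H^1(\gl_1)$ to $\pm1$. Thus $H^*(\fl_m)=\ker\partial\oplus w\ker\partial$, and $E_3$ has series $\Pi_m$. This is the series in characteristic zero, so by semicontinuity $E_3=E_\infty$. In particular $\ker\partial$ is the image of $H^*(\gl_m)$, and (1) follows.

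For (2), apply Lemma \ref{descent} to $\sigma:H\to H$, for which $\Delta=\det^n$. It lifts $R\sigma_*\FF$ to the degree zero part of $\cD(H,\det)$. Since $n<p$, the modules in this part are semisimple. The weights of $\bigwedge^*\fg^*$ have coordinates of absolute value less than $p$, so the cohomology modules of $R\sigma_*\FF$ are trivial. Every class in $H^i(\fg)$ is therefore given by a map $\FF\to R\sigma_*\FF[i]$ in $\cD(H,\det)$. Pull this map back along $\sigma$ and compose with the counit.
\end{proof}

\subsection{The functor $\Phi$}

Fix $k$ with $1\leq k\leq n$. Let $T_k$ be the $k$th symmetric power of the standard representation, a simple module. Define endofunctors of $\cD(H)$ by
$$
\Phi X=R\phi_*(V_k\otimes X),\qquad\Phi^\dagger X=R\phi_*(V_k^\dagger\otimes X).
$$
To study them, factor $\phi$ as
$$
\bar H_1\xrightarrow{\ \pi_1\ }\bar H_2\xrightarrow{\ \pi_2\ }\bar H_3\subset\bar H.
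$$
The map $\pi_1$ is the quotient by the ideal where $a,b,d\in W[\sigma]$ and $c=0$. Thus $\bar H_2$ has coordinates $(a,b,c,d)$, and $\pi_1$ applies $\sigma$ to $a$, $b$ and $d$. The map $\pi_2$ replaces $b$ by $pb=\Ver\sigma b$. It is the quotient by the ideal where $b\in W[\sigma]$ and the other entries vanish. Its image $\bar H_3$ is the ring of matrices with upper right block in $\Ver W$, and $H/H_3=\mathbb P^{n-1}$.

Lemma \ref{descent} applies to both maps. Let $\fp=\fl\oplus\fu\subset\fg$ be the block upper triangular subalgebra. Then
\begin{equation}\label{deltas}
\fn=\fp,\ \ \Delta=a^n\delta^{n-1}\ \text{ for }\pi_1;\qquad
\fn=\fu,\ \ \Delta=a^{n-1}\ \text{ for }\pi_2.
\end{equation}
In particular $\Phi$ and $\Phi^\dagger$ do take values in $\cD(H)$.

\begin{lem}\label{phi}
\begin{enumerate}
\item There is a natural equivalence $\Phi^\dagger(X^*)\simeq\Phi(X)^*[-e]$.
\item The functor $\Phi$ takes degree $j$ to degree $(j+kn)/p$. It kills every simple module whose central character is not that of $T_k$.
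\item Suppose all coordinates of all weights of $X$ are at most $m$. Then the weights $\nu$ of $R(\pi_2\pi_1)_*(V_k\otimes X)$ satisfy
$$
\nu_1\leq\frac{m+kn}p,\qquad\nu_i\leq1+\frac{m+n-1}p\quad(i\geq2).
$$
\item If $Z$ is an $H_3$-module, the coordinates of the weights of $R\Ind_{H_3}^HZ$ are at most the largest of the numbers $\nu_1$ and $\nu_i-1$, for $i\geq2$ and $\nu$ a weight of $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
The top exterior powers of $\fp$ and $\fu$ are both $\Omega$, and the canonical bundle of $H/H_3$ is $\Omega^{-1}$. Apply Poincar\'e duality for $\fp$ and $\fu$, and Serre duality for $H/H_3$. They show that $R\phi_*\Omega$ has top cohomology $\FF$ in degree $\dim\fp+2(n-1)=e$. They also show that the resulting pairing $\Phi X\otimes\Phi^\dagger(X^*)\to\FF[-e]$ is perfect. This is (1).

The map $\pi_1$ raises the torus to the $p$th power, which gives the statement on degrees. Since $kn\equiv-k$ mod $p$, we have
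$$
H^*(\fp,V_k\otimes X)=\mathrm{Ext}^*_{\fg}(U(\fg)\otimes_\fp a^k,X).
$$
The induced module has the central character of $T_k$, and (2) follows. For (3), the weights of $\bigwedge^*\fp^*$ have first coordinate at most $0$ and other coordinates at most $n-1$. For $\bigwedge^*\fu^*$ the bounds are $0$ and $1$. For (4), filter $Z$ by simple modules, and then by characters of a Borel subgroup of $\GL_n$. Then apply the strong linkage principle \cite[II.6.13]{Jan}.
\end{proof}

\subsection{The other strata}

The twist by $\Omega$ makes the strata $\cX_t$ acyclic.

\begin{prop}\label{local}
For $1\leq k\leq n$ we have $P_k\cong H^*(\cX,V_k^\dagger)$, as modules over $H^*(\cX,\cO)$.
\end{prop}

\begin{proof}
Use the chromatic resolution of $V_k^\dagger$ by means of the regular sequence $v_1,\dots,v_{n-1}$. By Proposition \ref{strata}(2), its last term contributes $P_k$. The $t$th term, for $t<n$, has an exhaustive filtration whose quotients are line bundles $\omega^i\otimes\det^{-1}$ on $\cX_t$. We show that these are acyclic, using Proposition \ref{strata}(3).

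The group $\GL_m(\Z_p)$ acts on such a line bundle by the determinant of its standard representation $\mathrm{std}=\FF_p^m$. The Cartier dual of $\cN_t$ is a smooth formal group of dimension $t-1$. So the cohomology of $\mathrm{Hom}(\Z_p^m,\cN_t)$ is $\bigwedge^*(\mathrm{std}^{\oplus(t-1)})$. It therefore suffices to show that $H^*(\GL_m(\Z_p),Y)=0$ for
$$
Y=\det(\mathrm{std})\otimes{\textstyle\bigwedge^i}(\mathrm{std}^{\oplus(t-1)}).
$$
This module has positive degree $j$, and its weights have coordinates at most $t$.

By Lang's theorem and Lemma \ref{trace}, this cohomology is the trace of the functor $X\mapsto R\sigma_*(Y\otimes X)$ on $\cD(\GL_m(W))$. By (T1), only modules of degree $j/(p-1)>0$ contribute. If the weights of $X$ have coordinates at most $c$, then those of its image have coordinates at most
$$
(c+t+m-1)/p=(c+p-2)/p.
$$
After finitely many steps all coordinates are at most $0$, which is impossible for a non-zero module of positive degree. Now apply (T3).
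\end{proof}

\subsection{Contraction of poles}

\begin{prop}\label{contract}
If $N,N'\geq1$ and $N+n-1\leq pN'$, then $\Phi$ lifts to a functor $\cD(H,\det^N)\to\cD(H,\det^{N'})$, naturally in $N$ and $N'$.
\end{prop}

\begin{proof}
If $X$ has poles $\det^N$, then the $H_1$-module $V_k\otimes X$ has poles $a^{N-1}\delta^N$. By Lemma \ref{descent} and \eqref{deltas}, $R\pi_{1*}$ lifts to a functor with values in $\cD(H_2,(a\delta)^{N'})$. In the same way $R\pi_{2*}$ then takes us to $\cD(H_3,\lambda)$, where $\lambda=a^{n-1}(a\delta)^{N'}$.

It remains to lift $R\Ind_{H_3}^H$. Apply $\Ind_{H_3}^H$ to the cobar resolution by cofree comodules over $\lambda^{-1}\cO(\bar H_3)$. We need to know that
$$
R\Ind_{H_3}^H\bigl(\lambda^{-1}\cO(\bar H_3)\bigr)=\det{}^{-N'}\cO(\bar H).
$$
The multiplication map $\bar H_3\times^{H_3}H\to\bar H$ is the blow-up of the locus where the first row lies in $\Ver W$. This is a linear subspace of codimension $n$, and the exceptional divisor $\mathsf E$ is the zero locus of $a$. The left side is thus the cohomology of $\det^{-N'}\cO((n-1)\mathsf E)$ on the blow-up. Since $\cO((n-1)\mathsf E)$ is the relative canonical bundle, its derived direct image is $\cO$.
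\end{proof}

Let $\cB_N$ be the summand of $\cD(H,\det^N)$ which has degree $k$ and the central character of $T_k$. We again write $\Phi$ for the corresponding diagonal entry of the lifted functor.

\begin{cor}\label{reduce}
For each $N\geq1$, the graded vector space $P_k$ is the cohomology of $\Tr(\cB_N^\op,\Phi)[-e]$.
\end{cor}

\begin{proof}
By Proposition \ref{local}, Lemma \ref{trace} and Lemma \ref{phi}(1), $P_k$ is the cohomology of $\Tr(\cD(H)^\op,\Phi)[-e]$. By Lemma \ref{phi}(2) and (T1), we may replace $\cD(H)$ by $\mathrm{colim}_N\cB_N$. Since $N+n\leq pN$, Proposition \ref{contract} factors $\Phi$ on $\cB_{N+1}$ through $\cB_N$. By (T2), all the transition maps are equivalences on traces.
\end{proof}

Finally we evaluate $\Phi$ on $T_k$. Let $L=\GL_1(W)\times\GL_{n-1}(W)\subset H_1$. Then $\phi|_L=\sigma$, and we set $\Phi_L=R\sigma_*(V_k\otimes-)$ on $\cD(L)$. Let $\res$ be restriction to $L$ followed by projection onto the weights with first coordinate $k$. Base change gives a natural map $\res\circ\Phi\to\Phi_L\circ\res$, and $\res\,T_k=a^k$.

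\begin{lem}\label{levi}
The map $\res\,\Phi T_k\to\Phi_L(a^k)$ is an equivalence, and both sides have cohomology $\Lambda\otimes a^k$. This remains true if $\Phi T_k$ is replaced by its component with the central character of $T_k$.
\end{lem}

\begin{proof}
Let $Z=R(\pi_2\pi_1)_*(V_k\otimes T_k)$. By Lemma \ref{phi}(3), all coordinates of its weights are at most $k$. First coordinate $k$ can arise only from $\bigwedge^*\fl^*$ and the highest weight line of $T_k$. So $\res\,Z=\Phi_L(a^k)$. This has cohomology $\Lambda\otimes a^k$, because the only weight of $\bigwedge^*\fl^*$ divisible by $p$ is zero.

Hence each composition factor of the cohomology of $Z$ is either $a^k$ or has first coordinate less than $k$. In the first case $R\Ind$ gives $T_k$. In the second, Lemma \ref{phi}(4) shows that it gives a complex killed by $\res$. Both statements follow.
\end{proof}

\section{The calculation of the cohomology}

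The answer depends on the structure of the categories $\cB_N$. For $k\geq2$ we meet a semisimple block. For $k=1$ we meet the principal block of the symmetric group $\Sigma_p$, and this accounts for the periodicity of $M_1$.

\subsection{The semisimple case}

\begin{lem}\label{semisimple}
For $2\leq k\leq n$, the category $\cB_2$ is the derived category of finite dimensional vector spaces, generated by $T_k$.
\end{lem}

\begin{proof}
Twist by $\det^2$, so that we are dealing with comodules over the degree $k+2n$ part of $\cO(\bar H)$. Adding $(n-1,\dots,0)$ to the highest weight of $\det^2\otimes T_k$ gives
$$
(p+k,n,n-1,\dots,2).
$$
Among sets of $n$ distinct non-negative integers with this multiset of residues mod $p$, this is the unique one of least sum. So no other simple polynomial module of the same or smaller degree has this central character.

Filter $\cO(\bar H)$ lexicographically by the degrees in the higher Witt coordinates. The bottom piece is $\cO(\Mat_n)$. Each other piece is the tensor product of a Frobenius twist with a polynomial module of smaller degree, so it has other central characters. Our block is therefore a block of a Schur algebra with one simple module. A simple $\GL_n$-module has no self-extensions, so the block is semisimple.
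\end{proof}

\begin{prop}\label{generic}
For $2\leq k\leq n$, the Poincar\'e series of $M_k$ is $(1+z)\Pi_{n-1}$, and $M_k$ is generated over $M_0$ in degrees $0$ and $1$.
\end{prop}

\begin{proof}
By Lemma \ref{semisimple}, the functor $\res$ identifies $\cB_2$ with complexes of vector spaces. By Lemma \ref{levi}, $\Phi T_k=\Lambda\otimes T_k$. So Corollary \ref{reduce} gives
$$
P_k\cong\RHom_{\cB_2}(\Phi T_k,T_k)[-e]=\Lambda^*[-e].
$$

Let $\xi\in H^*(H,\FF)$ be a class as in Lemma \ref{lie}(2). By Lemma \ref{trace}, it acts on $P_k$ by composition with $\Phi(\xi\otimes T_k)$. The morphism $\xi\otimes T_k$ comes from $\cB_p$, and $p+n-1\leq2p$. By Proposition \ref{contract}, $\Phi(\xi\otimes T_k)$ comes from $\cB_2$. It is therefore determined by its image under $\res$. By Lemma \ref{levi}, that image is multiplication by $\xi|_\fl$ on $\Lambda$.

Since $\widehat M_k=0$, Theorem \ref{tate}(3) now gives $M_k\cong\Lambda$, with the image of $\xi$ in $M_0$ acting as $\xi|_\fl$ up to sign. Apply Lemma \ref{lie}.
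\end{proof}

\subsection{The periodic case}

Now let $k=1$. Let $\cR\subset\cB_1$ be the thick subcategory generated by $T_1$. Let $m:\cR\to\cD(\FF)$ send an object to the complex of vector spaces underlying its image under $\res$.

\begin{lem}\label{brauer}
\begin{enumerate}
\item $\cB_1$ is the bounded derived category of the principal block of $\FF\Sigma_p$, with $T_1$ corresponding to the trivial module.
\item $\Phi(\cB_1)\subseteq\cR$.
\item On $\cR$ there is a natural equivalence $m\Phi\simeq\Lambda\otimes m$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After twisting by $\det$ we are dealing with comodules over the degree $p$ part of $\cO(\bar H)$. The simple modules $S_0,\dots,S_{n-1}$ with the given central character have the hooks $(p-i,1^i)$ as highest weights. Here $S_0$ is the Frobenius twist of $T_1$, and $S_{n-1}=\det\otimes T_1$.

The corresponding block of the Schur algebra is well known \cite{Erd}. Its quiver is the line $0,1,\dots,n-1$ with an arrow in each direction along each edge. Two consecutive arrows in the same direction compose to zero, the two $2$-cycles at an interior vertex agree, and the $2$-cycle at $0$ vanishes.

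In degree $p$ we have $\cO(\bar H)/\cO(\Mat_n)=S_0^*\boxtimes S_0$. So the basic algebra of our block maps onto this one, with a one dimensional kernel at the vertex $0$.

We claim that $S_0$ has no self-extension. A non-split one would embed in the degree $p$ part of $\cO(W^n)$. This space is spanned by the first Witt coordinates $w_{i,1}$ and the monomials of degree $p$ in the $w_{i,0}$. By its weights, the extension would be the span of the $w_{i,1}$ and the $w_{i,0}^p$. But a root vector carries $w_{1,1}$ to $-w_{1,0}^{p-1}w_{2,0}$, so this span is not a submodule.

Thus the quiver is unchanged, and the kernel is spanned by the $2$-cycle at $0$. Our algebra is therefore the Brauer tree algebra of a line with $p-1$ edges and no exceptional vertex, with $S_{n-1}$ at one end. This is the principal block of $\FF\Sigma_p$.

(2) The weights occurring in $\cB_1$ have coordinates at most $n$. By Lemma \ref{phi}(3) and (4), those occurring in $\Phi(\cB_1)$ have coordinates at most $1$. The only simple module of the block with this property is $T_1$.

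(3) The functor $\res$ on $\cR$ factors through the part of $\cD(L,a\delta)$ of bidegree $(1,0)$. Twisting by $a\delta$ turns these modules into polynomial modules of bidegree $(2,n-1)$, so they are semisimple. Hence $\res\simeq m\otimes a$ on $\cR$. By Lemma \ref{levi}, $\res\circ\Phi\simeq\Phi_L\circ\res$ on $\cR$, and (3) follows.
\end{proof}

Recall that $H^*(\Sigma_p,\FF)$ is the tensor product of a polynomial algebra on a class $\eta$ of degree $q$ and an exterior algebra on a class of degree $q-1$. The class $\eta$ gives a natural transformation of the identity of $\cB_1$. It therefore acts on traces.

\begin{lem}\label{cofiber}
The cofiber of $\eta$ on $\Tr(\cB_1^\op,\Phi)$ has Poincar\'e series $(1+z^{q-1})$ times that of $\Lambda^*$.
\end{lem}

\begin{proof}
Duality for $\Sigma_p$-modules identifies $\cB_1^\op$ with $\cB_1$. So we may work with an endofunctor $\Psi$ of $\cB_1$ which has values in $\cR$ and satisfies $m\Psi\simeq\Lambda^*\otimes m$ on $\cR$.

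As in Lemma \ref{trace}, the trace of $\Psi$ is the cohomology of $\Sigma_p$ acting diagonally on $\Psi(\cO(\Sigma_p))$. This is a bounded complex of finite dimensional bimodules. Hence $\eta$ is an isomorphism in large degrees, and its cofiber has finite dimensional cohomology.

By (T2) we may replace $\cB_1$ by $\cR$, the category of perfect modules over $R=C^*(\Sigma_p,\FF)$. Since $R$ is simply connected, its modules and bimodules are filtered by their cohomology groups, with trivial actions on the quotients.

Let $I$ be the trivial $R$-module, an ind-object of $\cR$, so that $m(I)=\FF\otimes_R\FF$. The module $R/\eta$ has one dimensional cohomology in degrees $0$ and $q-1$. It is therefore the fiber of a map $\mu:I\to I[2-q]$. The complex $m(R/\eta)$ also has one dimensional cohomology in degrees $0$ and $q-1$, while $H^{q-2}m(I)\neq0$. It follows that $\mu$ is onto on $H^*m(I)$, and that $H^*m(I)$ has series $(1+z^{q-1})/(1-z^{q-2})$.

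As a bimodule, $R/\eta$ is the fiber of an endomorphism $\theta$ of degree $2-q$ of the trivial bimodule. The trivial bimodule is the functor $I\otimes m(-)$, and the trace of $I\otimes m\Psi(-)$ is
$$
m\Psi(I)\simeq\Lambda^*\otimes m(I).
$$
So the cofiber we want is the fiber of $\theta$ on this complex. For degree reasons $\theta$ is the sum of a multiple of $\mu$ and an endomorphism of $m$. In particular it commutes with $\mu$.

It follows that $\mu$ acts surjectively on the cokernel of $\theta$. That cokernel is finite dimensional and $\mu$ has non-zero degree, so the cokernel vanishes. The cohomology of the fiber is thus the kernel of $\theta$. Its series is $(1-z^{q-2})$ times that of $\Lambda^*\otimes H^*m(I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coh}(1)]
By Corollary \ref{reduce} and Lemma \ref{cofiber}, $P_1$ is a finitely generated $\FF[\eta]$-module, and the cofiber of $\eta$ has total dimension $2^{n+1}$. By Theorem \ref{tate}, $P_1$ is dual to $\widehat M_1$ in degrees above $e$, so it has rank $2^{n+1}$. Hence it is free. Its generators have the degrees $e-i$ and $e-i+q-1$, where $i$ runs through the degrees of a basis of $\Lambda$.

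We next show that some class in $M_0$ of positive degree acts injectively on $P_1$. We have $T_1\otimes T_1^*=\FF\oplus\mathfrak{sl}_n$, and $\mathfrak{sl}_n$ has non-trivial central character. So there is a class $\tilde\eta\in H^q(H,\FF)$ which agrees with $\eta$ on $T_1$.

Let $\iota:\cB_1\to\cD(H)$ be the natural functor. Both $\eta$ and $\tilde\eta$ give natural transformations of $\iota\Phi$, and they commute. As a complex of bimodules, $\Phi$ is a finite extension of external products with second factor $T_1$. The difference $\tilde\eta-\eta$ vanishes on these, so it is nilpotent on $\iota\Phi$. Thus $\tilde\eta^{p^j}=\eta^{p^j}$ on $\iota\Phi$ for large $j$.

The isomorphism of Corollary \ref{reduce} factors through the Hochschild homology of $\cB_1^\op$ with coefficients in $\RHom_H(\iota\Phi-,\iota-)$. On that group both classes act. It follows that $\tilde\eta^{p^j}$ acts on $P_1$ as $\eta^{p^j}$, so injectively.

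Now dualize the sequence of Theorem \ref{tate}(3). The kernel of $P_1\to(\widehat M_1)^*$ is an $M_0$-submodule which vanishes in degrees above $e$, so it is zero. Using the periodicity of $\widehat M_1$, we get
$$
\dim M_1^s=\dim\widehat M_1^s-\dim P_1^{e-s-1}=\dim\bigl(P_1[\eta^{-1}]/P_1\bigr)^{e-s-1}.
$$
The Poincar\'e series of $M_1$ is therefore that of $\Lambda$ multiplied by $(1+z^{q-1})/(1-z^q)$.
\end{proof}

\subsection{Multiplication by $v_1$}

Let $I_t=(p,v_1,\dots,v_{t-1})$.

\begin{lem}\label{invariants}
Let $2\leq t\leq n-1$. If $j<p^t-1$ and $j\neq0$, then $H^0(\SS,E_{2j}/I_t)=0$.
\end{lem}

\begin{proof}
Let $f$ be a non-zero invariant, and suppose first that $t=n-1$. Then $f^{p^t-1}/v_t^j$ is an invariant element of $\FF((u_t))$ of non-zero valuation. So $\SS$ acts on this field through a finite group. An open subgroup of $\SS$ then acts faithfully on a formal group of height $n-1$. This is impossible, since $n^2>(n-1)^2$.

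For smaller $t$, write $f=v_t^if'$ with $f'$ non-zero mod $v_t$. By downward induction $f'$ has degree zero. So $j=i(p^t-1)$ with $i\geq0$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coh}(2)]
Proposition \ref{generic} gives the Poincar\'e series. For $2\leq k\leq n$, Lemma \ref{invariants} gives $H^0(\SS,V_k/v_1)=0$. So $v_1:M_{k-1}^s\to M_k^s$ is injective for $s=0,1$. These groups have dimension $1$ for $s=0$ and $2$ for $s=1$, so the maps are bijective. By Proposition \ref{generic}, $v_1^{k-1}:M_1\to M_k$ is onto.
\end{proof}

\section{The comparison with $\Pic(\cL_n)$}

The invariant $\tau$ of an exotic $E(n)$-local spectrum is killed by a power of $v_1$. We show that this fails for some elements of $\kappa_n$. The argument is patterned on Hida's treatment of the operator $U_p$.

\begin{prop}\label{torsionfree}
No non-zero element of $M_2$ is killed by a power of $v_1$.
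\end{prop}

\begin{proof}
By Gross and Hopkins \cite{GH}, $\Omega$ is the twist of $\omega^n=V_1$ by a character with values in $\FF_p^\times$. The Cartier operator on $\Omega$ therefore gives equivariant additive maps
$$
U:V_{pj+1}\to V_{j+1},\qquad U(f^pw)=fU(w)\quad\text{for }f\in V_j,\ w\in V_1.
$$

We first check that $U(v_1)\neq0$. The group $C_p$ acts freely on the punctured spectrum of $A$, because formal groups of height less than $n$ have no automorphisms of order $p$. So $\widehat H^*(C_p,H^{n-1}_\fm(A))$ is a shift of $\widehat H^*(C_p,A)$. By Theorem \ref{tate}(1), Frobenius is bijective on it. Dually, $U$ is bijective on $\widehat H^*(C_p,V_1)$, where $v_1\neq0$. Since $M_1^0$ is one dimensional, $U(v_1)$ is a non-zero multiple of $v_1$.

Let $\mathrm{Fr}:M_1\to M_p$ be induced by the $p$th power map. We have just shown that $U$ carries $v_1\mathrm{Fr}(M_1)$ onto $v_1M_1=M_2$. The formula for the right unit on $v_2$ gives $v_1\mathrm{Fr}(h_0)=v_1^ph_0$, and Frobenius fixes the classes of $\Xi$. By Corollary \ref{integral}, therefore,
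$$
v_1\mathrm{Fr}(M_1)\subseteq v_1^pM_1=v_1^{p-1}M_2.
$$
So $U_2=U\circ v_1^{p-1}$ maps the finite group $M_2$ onto itself, and is bijective.

If $v_1^iw=0$ with $i\geq1$, then $v_1^{i-1}U_2w=U(v_1^{pi-1}w)=0$. By induction $U_2^iw=0$, and so $w=0$.
\end{proof}

\begin{proof}[Proof of the last part of Theorem \ref{main}]
Consider the composite
$$
\kappa_n\xrightarrow{\ \tau\ }H^{q+1}(\GG,E_q)\longrightarrow M_1^{q+1}\xrightarrow{\ v_1\ }M_2^{q+1}.
$$
The map $\tau$ is onto by Theorem \ref{survive}. By Corollary \ref{integral}, the image of the composite is $v_1h_0\Xi^q$. This is the mod $p$ reduction of $H^{q+1}(\GG,E_{2q})$, so it is isomorphic to $(\Z/p)^{b_1}$. The subset $\{3,2n-3\}$ shows that $b_1\geq1$.

Let $Z\in\kappa(\cL_n)$. By naturality of the Adams--Novikov spectral sequence, $\tau(L_{K(n)}Z)$ comes from $\mathrm{Ext}^{q+1,q}_{E(n)_*E(n)}(E(n)_*,E(n)_*)$. After reducing mod $p$ and inverting $v_1$, these Ext groups become the cohomology of the height one stabilizer group \cite{HS}. That cohomology vanishes above degree $1$. So the image of $Z$ in $M_2$ is killed by a power of $v_1$, and it is zero by Proposition \ref{torsionfree}. The cokernel of $\kappa(\cL_n)\to\kappa_n$ therefore maps onto $(\Z/p)^{b_1}$.
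\end{proof}

\end{document}
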